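\documentclass{amsart}
\usepackage{amssymb}

\def\cdh{\mathrm{cdh}}
\def\oo{\otimes}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\uHH}{\underline{HH}}
\newcommand{\uA}{\underline{A}}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sB}{\mathsf B}
\newcommand{\on}{\ \mathrm{on}\ }

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
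\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[equation]{Example}
\newtheorem*{notation}{Notation}

\begin{document}

\title{Halving the bound in Vorst's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a perfect field of any characteristic, we prove that a
$K_{n+1}$-regular algebra of finite type and dimension at most $2n$ is
smooth. It follows that a quasi-projective scheme $X$ of dimension $d$ is
smooth as soon as $K_i(X)\cong K_i(\bbL)$ for $i\le\lceil d/2\rceil+1$,
where $\bbL$ is the line bundle of an ample invertible sheaf. The proof
rests on a duality for $cdh$ Hochschild homology and does not use
resolution of singularities.
\end{abstract}

\maketitle

\section*{}

A ring $R$ is $K_m$-regular if $K_i(R)\cong K_i(R[t_1,\dots,t_r])$ for all
$r$ and all $i\le m$. Vorst conjectured in \cite{Vorst} that a
$d$-dimensional algebra of finite type over a field is regular if it is
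$K_{d+1}$-regular. This was proved in characteristic~0 by Corti\~nas,
Haesemeyer and Weibel \cite{CHW}. Over perfect fields of characteristic $p$
it was proved by Geisser and Hesselholt \cite{GH} assuming resolution of
singularities, and by Kerz, Strunk and Tamme \cite{KST} unconditionally.
Haesemeyer and Weibel \cite{HW} extended the characteristic~0 result to
quasi-projective schemes, with the same bound $d+1$, by using the line bundle
of an ample sheaf in place of the affine line.

We show that about half of these $K$-groups suffice, in every characteristic.

\begin{thm}\label{main}
Let $X$ be a quasi-projective scheme of dimension $d$ over a perfect field,
let $\cL$ be an ample invertible sheaf, and put $\bbL=\Spec(\Sym\cL)$.
If $K_i(X)\to K_i(\bbL)$ is an isomorphism for all
$i\le\lceil d/2\rceil+1$, then $X$ is smooth.
\end{thm}

The essential case is the affine one, which we will prove first.

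\begin{cor}\label{affine}
Let $R$ be an algebra of finite type over a perfect field. If $R$ is
$K_{n+1}$-regular and $\dim R\le2n$, then $R$ is smooth.
\end{cor}

Thus $K_2$ detects every singular surface, and $K_3$ every singular threefold
or fourfold. In characteristic~0 we may enlarge the ground field, and obtain:

\begin{cor}\label{codim}
Let $X$ and $\bbL$ be as in Theorem \ref{main}, over a field of
characteristic~0. If $K_i(X)\cong K_i(\bbL)$ for all $i\le n+1$, then $X$ is
regular in codimension $\le2n$.
\end{cor}

Under the same hypothesis, \cite{HW} gives regularity in codimension $\le n$.
Better bounds than Vorst's have appeared for special classes of singularities
in characteristic~0. Haesemeyer and Weibel \cite{HW2} proved Corollary
\ref{codim} for affine local complete intersections, and Shen \cite{Shen}
showed by Hodge theory that these are smooth if they are $K_2$-regular.
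The same holds for affine toric varieties \cite{HHW}; for finite quotient
singularities see \cite{SS}. We do not settle whether $K_2$-regularity
always implies regularity. Nor does our method give Corollary \ref{codim} in
characteristic $p$, or apply in mixed characteristic.

Here is the idea. The hypothesis of Corollary \ref{affine} says that
Hochschild homology agrees with its $cdh$ version up to degree $n$. Modulo a
system of parameters, the $cdh$ version satisfies a weak Poincar\'e duality
between degrees $j$ and $d-j$ (Theorem \ref{duality}). If $d\le2n$, we can
place both degrees in the known range. This forces certain differential forms
to vanish, and an elementary argument with secant lines shows that they cannot
all vanish at a singular point. The duality comes from the class of the
diagonal, as it does for smooth proper dg algebras \cite{Shk}. The new point is
that this class extends over the singular locus after it is multiplied by a
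function vanishing there.

Sections \ref{sec:nil} and \ref{sec:cdh} supply the substitutes for resolution
of singularities that we need. They are preparatory, and we claim no priority
for them. Section \ref{sec:dual} contains the duality and Section
\ref{sec:forms} the nonvanishing of forms. We combine these in Section
\ref{sec:proof}, and discuss the hypotheses in Section \ref{sec:ex}.

\begin{notation}
Throughout, $k$ is a perfect field. Unless another base is shown, tensor
products and Hochschild homology $HH$ are taken over $k$. Tensor products of
modules are derived, and $K$-theory is nonconnective. We index homologically,
with $\pi_n(E[1])=\pi_{n-1}E$, and call $E$ \emph{$n$-connected} if
$\pi_iE=0$ for $i\le n$. Connes' operator is written $\sB$, and $dy$ denotes
$\sB y\in HH_1$.
\end{notation}

\section{Nil-terms of valuation rings}\label{sec:nil}

We need to know that a tensor product of two valuation rings is $K$-regular.
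Such a ring need not be coherent, so Quillen's d\'evissage does not apply.
The argument below is modelled on the work of Burklund and Levy \cite{BL} and
Efimov \cite{Ef} on coconnective rings.

Let $B$ be an associative ring spectrum with $\pi_iB=0$ for $i>0$. We give the
category $D(B)$ of right modules the $t$-structure generated by $B$. Then
$D_{\le0}$ consists of the modules with no homotopy in positive degrees, and
perfect modules are bounded. By compactness, if $\cS',\cS''$ are classes of
perfect modules, then an extension of a filtered colimit from $\cS''$ by a
filtered colimit from $\cS'$ is a filtered colimit of extensions of objects of
$\cS''$ by objects of $\cS'$. We will use this without comment.

\begin{defn}
The ring $B$ has \emph{width $\le w$} if every object in the heart of $D(B)$ is
a filtered colimit of perfect modules lying in $D_{[0,w]}$. A ring map
$f:B\to B'$, with cofiber $Q$, has \emph{gap $g$} if $-\oo_BQ$ sends
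$D_{\le0}$ to $D_{\le-g}$. We always take $g\ge1$; then $B'$ is coconnective
and $f^*=-\oo_BB'$ is $t$-exact.
\end{defn}

\begin{lem}\label{width}
Let $f:B\to B'$ have gap $1$. Every $M\in D(B')_{\le0}$ is a sequential colimit
of finite extensions of modules $f^*N$ with $N\in D(B)_{\le0}$. If $M$ is in the
heart, the $N$ may be taken in the heart. In particular, if $B$ has width
$\le w$, so does $B'$.
\end{lem}

\begin{proof}
Put $M_0=M$. Let $N_r$ be the underlying $B$-module of $M_r$ for the first
assertion, and its truncation $\tau_{\ge0}$ for the second. Let $M_{r+1}$ be the
cofiber of $f^*N_r\to M_r$. The triangle of $B$-modules
\[
N_r\oo_BQ\to M_r/N_r\to M_{r+1}
\]
shows that $M_{r+1}\in D_{\le0}$. It suffices to see that $\colim M_r=0$. In the
first case $M_r/N_r=0$. In the second, $M_r/N_r\in D_{\le-1}$ and
$M_r\in D(B')_{\ge0}$, so the colimit lies in $D(B')_{\le-1}\cap D(B')_{\ge0}=0$.
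\end{proof}

Given $f$, we write $A=B\times_{B'}B$, with projections $p_1,p_2$ and diagonal
$\delta:B\to A$. The cofiber of $\delta$ is $Q[-1]$. Hence $\delta$ has gap $g+1$
if $f$ has gap $g$.

\begin{lem}\label{K0}
If $B$ has width $\le w$ and $f$ has gap $w+1$, then
$\delta^*:K_0(B)\to K_0(A)$ is onto.
\end{lem}

\begin{proof}
Let $P$ be a perfect $A$-module, and put $P_l=p_l^*P$. Then
$f^*P_1\simeq f^*P_2$, and $P$ is the fiber product of $P_1$ and $P_2$ over this
module. The $t$-exact functor $f^*$ kills no nonzero object $N$ of the heart,
since otherwise $N\simeq N\oo_BQ[-1]\in D_{\le-2}$. So $P_1\in D_{\ge a}$ implies
$P_2\in D_{\ge a}$, and $P_1=0$ implies $P=0$.

Suppose that $P_1\in D_{[a,b]}$. Applying the width hypothesis to its Postnikov
layers, we see that $P_1$ is a retract of a module with a filtration
$0=X_{b+1}\to X_b\to\dots\to X_a$ whose layers $Z_c=X_c/X_{c+1}$ are perfect and
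lie in $D_{[c,c+w]}$. Adding to $P$ an object in the image of $\delta^*$, we may
assume that $P_1=X_a$. There is a triangle of $A$-modules
\[
\delta^*Z_a\to p_{1*}Z_a\to p_{2*}(Z_a\oo_BQ).
\]
Since $P_2\in D_{\ge a}$ and $Z_a\oo_BQ\in D_{\le a-1}$, the map $P_1\to Z_a$
lifts to a map $P\to\delta^*Z_a$. Its fiber $P'$ has $P'_1=X_{a+1}$. Repeating
this step, we find that $[P]=\sum\delta^*[Z_c]$.
\end{proof}

\begin{prop}\label{gap}
If $B$ has width $\le w$ and $f:B\to B'$ has gap $g$, then
$\pi_j\bigl(K(B')/K(B)\bigr)=0$ for $j\ge\max(1,w+2-g)$.
\end{prop}

\begin{proof}
The main theorem of Land and Tamme \cite{LT} provides a ring $C$ and a
commutative square $A\rightrightarrows B\rightrightarrows C$ over $B'$, which is
cartesian in $K$-theory and induces $B\oo_AB\simeq C$. As $p_1\delta$ is the
identity, we obtain
\begin{equation}\label{eq:shift}
K(C)/K(B)\simeq\bigl(K(A)/K(B)\bigr)[1].
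\end{equation}

The $A$-bimodule $B'$ is the pushout of $p_1$ and $p_2$. So $C\to B'$ has a
section under $B$, whose cofiber is $E=(I_1\oo_AI_2)[2]$; here $I_l$ is the
fiber of $p_l$. As $B$-bimodules, $I_1$, $I_2$ and $A/B$ are all equivalent to
$Q[-1]$. The bar construction relative to $B$ therefore gives an exhaustive
increasing filtration of $E$ with layers $Q^{\oo_Br}$, $r\ge2$. Since
$C/B\simeq Q\oplus E$, the map $B\to C$ has gap $g$. Since $B'/C\simeq E[1]$,
Lemma \ref{width} shows that $C$ has width $\le w$ and that $C\to B'$ has gap
$2g-1\ge g$. The section also shows that $B'/B\to B'/C$ is null.

We may thus iterate the construction, obtaining rings $B=C_0\to C_1\to\cdots$
with colimit $B'$. It suffices to show that $\pi_j(K(C_{r+1})/K(C_r))=0$ for
every $r$. Apply \eqref{eq:shift} to $C_r\to B'$. If $j=1$, the group vanishes by
Lemma \ref{K0}, because $\delta$ has a retraction. If $j>1$, it vanishes by
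induction on $j$, because $\delta$ has gap $g+1$.
\end{proof}

\begin{cor}\label{wdim}
If a ring $S$ has weak global dimension $\le w$, then $NK_j(S)=0$ for $j\ge w+2$.
\end{cor}

\begin{proof}
Every $S$-module is a finite extension of objects $F_i[i]$, with $F_i$ flat and
$0\le i\le w$. So $S$ has width $\le w$, by Lazard's theorem. The category
$\Perf(S[t]\on t=0)$ is generated by $S$, whose endomorphism ring
$S'=S\oplus S[-1]$ has gap $1$ over $S$. By the fundamental theorem,
$NK_{j+1}(S)\cong\pi_j(K(S')/K(S))$.
\end{proof}

As in \cite{CHWW}, we pass from high degrees to all degrees by enlarging the
field.

\begin{prop}\label{val}
If $V$ and $V'$ are valuation rings containing $k$, then $V\oo V'$ is
$K_m$-regular for all $m$.
\end{prop}

\begin{proof}
We may assume that $V$ and $V'$ have finite transcendence degrees $e$ and $e'$.
Extend $V$ to a valuation ring $\bar V$ of the algebraic closure of its fraction
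field; this is faithfully flat over $V$. By de Jong's theorem \cite{dJ} and the
valuative criterion, $\bar V$ is a filtered union of smooth $k$-algebras of
dimension $e$. The same applies to $V'$.

Put $S=(V\oo V')[t_1,\dots,t_r]$ and $k_s=k(u_1,\dots,u_s)$. Then $S\oo k_s$ has a
faithfully flat extension which is a filtered colimit of smooth $k_s$-algebras
of dimension $w=e+e'+r$. Hence $S\oo k_s$ has weak dimension $\le w$, for every
$s$. Multiplication by the symbol $\{u_1,\dots,u_s\}$ is an injection
$NK_j(S)\to NK_{j+s}(S\oo k_s)$, because the natural boundary map
$K_{j+1}(T((u)))\to K_j(T)$ is a left inverse to multiplication by $\{u\}$ for
any ring $T$. For large $s$, Corollary \ref{wdim} gives $NK_j(S)=0$.
\end{proof}

\section{$K$-regularity and $cdh$ descent}\label{sec:cdh}

For a presheaf of spectra $E$ on $k$-schemes of finite type, let $F_E$ be the
fiber of the sheafification $E\to\bbH_\cdh(-,E)$. We evaluate presheaves on
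arbitrary commutative $k$-algebras by taking filtered colimits. We will use
three standard facts \cite[\S2]{EHIK}. Colimits of $cdh$ sheaves are $cdh$
sheaves. If $E$ is $n$-connected on affine schemes, then $\bbH_\cdh(X,E)$ is
$(n-\dim X)$-connected. Finally, henselian valuation rings form a conservative
family of points.

We abbreviate $\bbH_\cdh(-,HH)$ to $\uHH$. It is a sheaf of
$E_\infty$-algebras with $S^1$-action. The next result is proved in
\cite{CHW} in characteristic~0.

\begin{prop}\label{conn}
Let $R$ be a filtered colimit of $k$-algebras of finite type and bounded
dimension. If $R$ is $K_{n+1}$-regular, then $F_{HH}(R)$ is $n$-connected.
\end{prop}

\begin{proof}
Fix $r\ge1$. Resolve the square-zero extension $B=\Z\oplus\Z[r]$ by a simplicial
polynomial ring $B_\bullet$ with $B_q=\Z$ for $q<r$. Consider the map
\[
G(S)=\bigl|K(S\oo_\Z B_\bullet)/K(S)\bigr|\longrightarrow
G'(S)=K(S\oo_\Z B)/K(S).
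\]
For a connective dg ring $S$, the fiber of
$K(S\oo_\Z-)\to K(\pi_0S\oo_\Z-)$ commutes with geometric realizations of
connective rings. Rationally this holds because it is relative cyclic homology
\cite{Good}. Modulo a prime it is relative topological cyclic homology
\cite{DGM}, and we use \cite[2.15]{CMM}. Hence the localizing invariant $G'/G$
takes the same value on $S$ and $\pi_0S$. By \cite[Thm.\,E]{LT}, it satisfies
$cdh$ descent. On the other hand, $G$ vanishes on valuation rings by
Proposition \ref{val}. Therefore $F_{G'}\simeq F_G\simeq G$.

The terms of the simplicial spectrum defining $G(R)$ are $(n+1)$-connected, and
they vanish in simplicial degrees $<r$. So $F_{G'}(R)$ is $(n+1+r)$-connected.
By the theorem of Dundas and McCarthy \cite{DM,DGM}, there is a natural map
$G'\to THH[r+1]$ whose fiber is $(2r-c)$-connected on affine schemes, for a
constant $c$. Taking $r$ large, we see that $F_{THH}(R)$ is $n$-connected.
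The same is then true of $F_{HH}(R)\simeq F_{THH}(R)\oo_{THH(k)}k$.
\end{proof}

In particular, $F_{HH}$ vanishes on smooth algebras. By Proposition \ref{val} and
a passage to the limit, it also vanishes on valuation rings and on their tensor
products $V\oo V'$.

\begin{cor}\label{Kunneth}
Let $X$ and $Y$ be of finite type over $k$.
\begin{enumerate}
\item The map $\uHH(X)\oo\uHH(Y)\to\uHH(X\times Y)$ is an equivalence.
\item The restriction of $\uHH$ to the Zariski site of $X$ is quasi-coherent.
\item If $X$ is integral, then $\colim HH(X')\simeq\colim\uHH(X')$, where $X'$
runs over the blow-ups of $X$ in nonzero ideals.
\end{enumerate}
\end{cor}

\begin{proof}
Both sides of (1) are $cdh$ sheaves in each variable. On stalks we get
$HH(V)\oo HH(V')\to\uHH(V\oo V')$, which is an equivalence. Similarly, for a
function $f$, the map of $cdh$ sheaves $\uHH(-)[1/f]\to\uHH(-[1/f])$ is an
equivalence on valuation rings; this proves (2).

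The limit of the $X'$ is the Riemann--Zariski space of $X$, a spectral space
whose local rings are valuation rings. The colimit of the Zariski cohomology
groups $H^a(X',\pi_bF_{HH})$ is its cohomology with coefficients in a sheaf
whose stalks vanish. The descent spectral sequences, in which
$0\le a\le\dim X$, now give $\colim F_{HH}(X')=0$.
\end{proof}

\section{Duality for $cdh$ Hochschild homology}\label{sec:dual}

We begin with a Gysin map for closed immersions that need not have finite
Tor-dimension. We write $HH(Y,Z)$ for the fiber of $HH(Y)\to HH(Z)$.

\begin{prop}\label{Gysin}
Let $Z\subset Y\subset W$ be closed immersions of affine schemes of finite type,
and suppose that $\cO_Y$ is a perfect complex on $W-Z$. Then there is an
$S^1$-equivariant map of $HH(W)$-modules
\[
g:HH(Y,Z)\to\uHH(W)
\]
which, on each affine open $W'\subset W-Z$, is the push-forward
$HH(Y\cap W')\to HH(W')$ followed by the canonical map.
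\end{prop}

\begin{proof}
Write $W=\Spec C$ and $Y=\Spec C/I$. For a $C$-algebra $D$, let $\cC_Y(D)$ be the
stable $\infty$-category of $(C/I)\oo_CD$-modules which are perfect over $D$.
This functor commutes with filtered colimits. Indeed, an object is a perfect
$D$-module $N$ with a map of dg $C$-algebras from $C/I$ to the bounded algebra
$\operatorname{End}_D(N)$, and $C/I$ has a free model with finitely many
generators in each degree.

Tensor product gives a $C$-bilinear functor
$\Perf(Y)\times\cC_Y(D)\to\Perf(D)$. Together with the Dennis trace, it induces
a natural map from connective $K$-theory to the spectrum of equivariant module
maps:
\begin{equation}\label{eq:action}
K^{\mathrm{cn}}(\cC_Y(D))\to\map^{S^1}_{HH(C)}\bigl(HH(Y),\uHH(D)\bigr).
\end{equation}
The target is a $cdh$ sheaf in $D$.

We claim that the forgetful map
$K^{\mathrm{cn}}(\cC_Y(D))\to KH(D\on Y)$ is the $cdh$ sheafification. Its
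target is a $cdh$ sheaf, so we may check this when $D$ is a valuation ring $V$.
Then $KH(V\on Y)\simeq K(V\on Y)$ is connective, since valuation rings are
$K$-regular and have no negative $K$-theory \cite{KM}. The ring $V$ is coherent,
and its finitely presented modules are perfect. Hence $\cC_Y(V)$ and
$\Perf(V\on Y)$ have bounded $t$-structures. Their hearts consist of the
finitely presented $V$-modules killed by $I$, and by a power of $I$,
respectively. The claim follows from the theorem of the heart \cite{Bar} and
Quillen's d\'evissage.

Thus \eqref{eq:action} factors through $KH(D\on Y)$. The same holds for $Z$,
compatibly with restriction of scalars $\cC_Z\to\cC_Y$. Taking cofibers at
$D=C$, we get a map
\[
KH(W-Z\on Y-Z)\to\map^{S^1}_{HH(W)}\bigl(HH(Y,Z),\uHH(W)\bigr).
\]
Let $g$ be the image of the class of $\cO_{Y-Z}$. Over $W'$ this class comes
from the object $\cO_{Y\cap W'}$ of $\cC_Y(W')$, which acts by push-forward.
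\end{proof}

For the rest of this section $k$ is algebraically closed, $X=\Spec R$ is
integral of dimension $d$, and $\bar X$ is an integral projective
compactification of $X$. For each blow-up $X'$ of $\bar X$, the functor
$R\Gamma:\Perf(X')\to\Perf(k)$ induces a trace $\tau_{X'}:HH_0(X')\to k$ with
$\tau_{X'}\sB=0$. These traces need not be compatible with pullback, so we take
a generalized limit. By Corollary \ref{Kunneth}(3), a class
$\alpha\in\pi_0\uHH(\bar X)$ defines the germ of a function
$X'\mapsto\tau_{X'}(\alpha)$ on the directed set of blow-ups. Choose a linear
form on the space of germs which sends the constant function $1$ to $1$. We
obtain a linear map
\[
\tau:\pi_0\uHH(\bar X)\to k
\]
such that $\tau\sB=0$, and $\tau(\alpha)=c$ whenever $\tau_{X'}(\alpha)=c$ for
all $X'$. We extend $\tau$ by zero to the other degrees.

Fix a maximal ideal $\fm$ of $R$ and elements $x_1,\dots,x_d\in\fm$ such that
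$\fm^{r+1}=(x_1,\dots,x_d)\fm^r$ for some $r$. Let $P=k[x_1,\dots,x_d]$, let
$\cK=R\oo_Pk$ be the Koszul complex, and put
\[
A=HH(R)\oo_R\cK,\qquad\uA=\uHH(R)\oo_R\cK.
\]
Since $\cK$ is supported at one point, the projection onto its top term extends
to a map $\epsilon:\cK\to\cO_{\bar X}[d]$. We define the \emph{residue} $\rho$
to be the composite
\[
\pi_d\uA\xrightarrow{\ \epsilon\ }\pi_0\uHH(\bar X)\xrightarrow{\ \tau\ }k.
\]

\begin{lem}\label{residue}
If $w\in\fm$ and $b\in\pi_dA$, then $\rho(wb)=0$.
\end{lem}

\begin{proof}
We show that $c=\tau_{X'}(\epsilon(wb))$ vanishes for each $X'$, by deforming to
the tangent cone. Let $\tilde R=R[s,\fm/s]\subset R[s^{\pm1}]$, and let
$\tilde\cK$ be the Koszul complex of $\tilde R$ on the elements $x_i/s$. Its
support $\Phi$ is finite over $k[s]$, by the choice of the $x_i$.

Represent $A$ by the normalized Hochschild complex with coefficients in $\cK$.
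Its term of degree $d$ is $\bigoplus_l\cK_{d-l}\oo\fm^{\oo l}$. The analogous
complex $\tilde A$ for $\tilde R$ over $k[s]$, with coefficients in $\tilde\cK$,
is a subcomplex of $A[s^{\pm1}]$; its Koszul generators are those of $\cK$
divided by $s$. Thus $\tilde A$ contains $s^{-d}A_d$, and $s^{-d-1}wb$ is a cycle
in $\tilde A$. The projection of $\tilde\cK$ onto its top term is $s^d\epsilon$.
So $s^{-1}\epsilon(wb)$ extends to a class in the group $HH_0$ of
$\Perf(\tilde R\on\Phi)$, taken relative to $k[s]$.

By taking a closure, extend $(X'\times_{\bar X}X)[s^{\pm1}]$ to a projective
$\tilde R$-scheme. Pull the class back to this scheme. Its support is proper
over $k[s]$, so we can push it forward to $HH_0(k[s]/k[s])=k[s]$. After
inverting $s$ the result is $c/s$. Hence $c=0$.
\end{proof}

\begin{thm}\label{duality}
Suppose that $R\to\pi_0\uHH(R)$ is onto. Let $a\in\pi_jA$ be such that
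$\rho(a\beta)=0$ for all $\beta\in\pi_{d-j}\uA$. Then $a\,dy=0$ in
$\pi_{j+1}\uA$, for every $y\in R$ vanishing on the singular locus of $X$.
\end{thm}

\begin{proof}
Let $\Sigma$ be the reduced singular locus. Apply Proposition \ref{Gysin} to the
diagonal embeddings $\Sigma\subset X\subset X\times X$. The source of $g$ is
supported on the diagonal, which is closed in $\bar X\times X$. By Corollary
\ref{Kunneth}(2), $g$ factors through sections with support on the diagonal, and
so extends to an equivariant map of sheaves on $\bar X\times X$. By Corollary
\ref{Kunneth}(1), it induces
\[
g:HH(X,\Sigma)\to\uHH(\bar X)\oo\uHH(X).
\]
Lift $y$ to $\tilde y\in\pi_0HH(X,\Sigma)$.

We claim that $(\tau\oo1)g(\tilde y)=y$. The left side comes from the domain $R$,
so we may check this on a nonempty smooth affine open $U\subset X$, where
$\uHH=HH$. On $\bar X\times U$, the class $g(\tilde y)$ comes from the usual
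push-forward $\Delta_*(y)\in HH_0(\bar X\times U)$. For a blow-up
$\pi:X'\to\bar X$, the operator $(\tau_{X'}\pi^*\oo1)\Delta_*$ is induced by
tensoring with $(R\pi_*\cO_{X'})|_U$. This perfect complex has rank one, so the
operator is the identity of $HH_0(U)=\cO(U)$. The claim follows. Since $g$
commutes with $\sB$ and $\tau\sB=0$, we deduce that
\begin{equation}\label{eq:dy}
(\tau\oo1)g(\sB\tilde y)=dy.
\end{equation}

Multiplication by $\sB\tilde y$, followed by $g$, is a map
$HH(X)[1]\to\uHH(X)\oo\uHH(X)$ of $HH(X)\oo HH(X)$-modules. Tensoring it with
$\cK$ in both variables gives a map of $A\oo A$-modules
\[
(A\oo_{HH(X)}A)[1]\to\uA\oo\uA.
\]
The inclusion of the top homotopy group, $k[d]\to k\oo_Pk$, is a map of
$k\oo_Pk$-modules. By base change it gives an $A\oo A$-linear map
$A[d]\to A\oo_{HH(X)}A$, which we normalize to be a section of $\epsilon\oo1$.
Let $\theta\in\pi_{d+1}(\uA\oo\uA)$ be the image of $1$ under the composite
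$A[d+1]\to\uA\oo\uA$. By linearity and \eqref{eq:dy},
\[
(a\oo1)\theta=(1\oo a)\theta\qquad\text{and}\qquad(\rho\oo1)\theta=\pm dy.
\]
Write $\theta=\sum\beta_l\oo\gamma_l$ and apply $\rho\oo1$ to the first identity.
We get $\pm a\,dy=\sum\rho(a\beta_l)\gamma_l=0$.
\end{proof}

\begin{cor}\label{vanish}
Suppose that $F_{HH}(R)$ is $n$-connected, and that $\max(1,d-n)\le i\le n$.
Let $w,y_1,\dots,y_i\in\fm$, with $y_1$ vanishing on the singular locus. Then
$w\,dy_1\cdots dy_i=0$ in $\pi_iA$.
\end{cor}

\begin{proof}
The fiber $F_{HH}(R)\oo_R\cK$ of $A\to\uA$ is $n$-connected. So
$\pi_qA\to\pi_q\uA$ is injective for $q\le n$ and surjective for $q\le n+1$.
Put $a=w\,dy_2\cdots dy_i$. As $d-i+1\le n+1$, every $\beta\in\pi_{d-i+1}\uA$
comes from $A$, and Lemma \ref{residue} gives $\rho(a\beta)=0$. By Theorem
\ref{duality}, $a\,dy_1$ vanishes in $\pi_i\uA$, and hence in $\pi_iA$.
\end{proof}

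\section{Forms at a singular point}\label{sec:forms}

We keep the notation of Section \ref{sec:dual}, and let $\fp$ be the ideal of the
reduced singular locus $\Sigma$. Assume that $\fp\subset\fm$, and that:
\begin{equation}\label{eq:general}
\begin{gathered}
\Sigma\text{ is smooth at }\fm,\qquad
\Omega^1_R/\fp\Omega^1_R\text{ is free over }R/\fp\text{ at }\fm,\\
\fp\not\subset(x_1,\dots,x_d)+\fm^2.
\end{gathered}
\end{equation}
Put $M=R/((x_1,\dots,x_d)+\fm^2)$. The map $\cK\to M$ induces maps
$\pi_iA\to HH_i(R,M)$ to Hochschild homology with coefficients in $M$.

\begin{prop}\label{nonvanish}
Suppose that $i=1$ or $1<i\le d/2$. Then there are $w,y_1,\dots,y_i\in\fm$, with
$y_1\in\fp$, such that $w\,dy_1\cdots dy_i\ne0$ in $HH_i(R,M)$.
\end{prop}

\begin{proof}
Let $E=(\fm/\fm^2)^*$ be the tangent space of $X$, and $T\subset E$ that of
$\Sigma$. Let $Z\subset E$ be the common kernel of the $x_l$. Its dimension is
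the embedding codimension $c\ge1$, and $M$ is the square-zero algebra
$k\oplus Z^*$.

Write the completion of $R$ at $\fm$ as $k[[E^*]]/I$, where the elements of $I$
have order at least~2. Let $q$ run over their quadratic parts, with polar forms
$b_q(z,\eta)=q(z+\eta)-q(z)-q(\eta)$. For $0\ne z\in Z$, put
\[
E_z=\{\eta\in E: b_q(z,\eta)=0\text{ for all }q\}.
\]
The vector $z$ defines a quotient $M_z\cong k[\varepsilon]/(\varepsilon^2)$ of
$M$. For $\eta\in E_z$, the constant vector field $\eta$ induces a derivation
$R\to M_z$. By the freeness assumption in \eqref{eq:general}, the partial
derivatives of the elements of $I$ vanish on $\Sigma$. Hence $b_q(-,T)=0$. So
$T\subset E_z$ for all $z$, and each $\eta\in T$ induces a derivation $R\to M$.
In both cases, cap product with the derivation acts on the classes
$w\,dy_1\cdots dy_i$, $w\in\fm$, as contraction with $\eta$.

\smallskip
(a) \emph{The conclusion holds if $c>i$.} By \eqref{eq:general}, we can choose
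$y_1\in\fp$ and $w,y_2,\dots,y_i$ so that these $i+1$ elements are linearly
independent in $Z^*$. The composite
\[
HH_i(R,M)\to HH_i(M)\xrightarrow{\ \sB\ }HH_{i+1}(M)\to
HH_{i+1}(M,k)=(Z^*)^{\oo(i+1)}
\]
sends $w\,dy_1\cdots dy_i$ to the antisymmetrization of
$w\oo y_1\oo\cdots\oo y_i$, which is nonzero.

\smallskip
(b) \emph{The conclusion holds if $\dim E_z\ge i$ and $E_z\ne T$ for some $z$.}
There is a $y_1\in\fp$ which does not vanish on $E_z$. Choose
$\eta_1,\dots,\eta_i\in E_z$ and $y_2,\dots,y_i$ so that $(\eta_a(y_b))$ is the
identity matrix, and choose $w$ with $z(w)=1$. Contracting with all the $\eta_a$
sends $w\,dy_1\cdots dy_i$ to $\pm\varepsilon\ne0$ in $HH_0(R,M_z)=M_z$.

\smallskip
(c) \emph{The conclusion holds for $i=1$.} By (a) we may assume that $c=1$. Then
$I$ is principal, so $\dim E_z\ge d>\dim T$, and (b) applies.

\smallskip
(d) \emph{Some $z\ne0$ has $\dim E_z\ge d-c$.} The local ring $R_\fm$ is unmixed
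and not regular, so its multiplicity is at least~2 by Nagata's theorem
\cite[40.6]{Nag}. This multiplicity is the degree of the finite projection from
the tangent cone to $E/Z$. Hence every fiber of the projection contains either
two points $\eta$ and $\eta+z$, or a point $\eta$ with a nonzero tangent vector
$z$. In either case $0\ne z\in Z$. As each $q$ vanishes on the tangent cone, the
pair $(\eta,z)$ lies in one of the two varieties
\[
\Gamma_\lambda=\{(\eta,z)\in E\times(Z-0):
b_q(z,\eta)+\lambda q(z)=0\text{ for all }q\},\qquad\lambda=0,1.
\]
Their union maps onto $E/Z$, so one of them has dimension $\ge d$. Its fiber
over $z$ is empty or a translate of $E_z$, and $\dim Z=c$. This proves (d).

\smallskip
Now let $1<i\le d/2$. By (a) we may assume that $c\le i$, and then (d) gives a
$z$ with $\dim E_z\ge i$. By (b) we may assume that $E_z=T$. Take $w$ and $y_1$ as
in (c). Choose $\eta_2,\dots,\eta_i\in T$ and $y_2,\dots,y_i\in\fm$ dual to each
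other. Since $y_1$ vanishes on $T$, contracting with $\eta_2,\dots,\eta_i$ sends
$w\,dy_1\cdots dy_i$ to $\pm w\,dy_1$, which is nonzero in $HH_1(R,M)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Recall that $K_m$-regularity is preserved by localization \cite{Vorst} and by
\'etale extension \cite{vdK}. A $K_1$-regular ring is reduced, and it is
seminormal because its Picard group is homotopy invariant \cite{Tra}.

\begin{proof}[Proof of Corollary \ref{affine}]
We may assume that $k$ is algebraically closed. Since $R$ is reduced, we may also
assume that $n\ge1$. Suppose that the singular locus $\Sigma=\Spec R/\fp$ of
$X=\Spec R$ is not empty. Shrinking $X$ around a generic point of $\Sigma$, we can
arrange that $\Sigma$ is smooth and irreducible, that it lies on every
irreducible component of $X$, and that $\Omega^1_R/\fp\Omega^1_R$ is free over
$R/\fp$. Fix a maximal ideal $\fm\supset\fp$.

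We first show that $X$ is irreducible. If not, let $I_1$ be the ideal of one
component and $I_2$ the ideal of the union of the others. Then $I_1\cap I_2=0$,
and $I_1+I_2$ has radical $\fp$. The extension
$R\subset R/I_1\times_{R/\fp}R/I_2$ is subintegral, so it is trivial by
seminormality. Hence $I_1+I_2=\fp$. Every component has larger dimension than the
smooth scheme $\Sigma$, so $\fp\not\subset I_l+\fm^2$ for $l=1,2$. We can
therefore choose $f_1\in I_1$ and $f_2\in I_2$ which are linearly independent in
$\fm/\fm^2$. As $f_1f_2=0$, the Dennis--Stein symbol $\langle tf_1,f_2\rangle$ is
defined in $K_2(R[t])=K_2(R)$. Its values at $t=0$ and $t=1$ agree, so
$\langle f_1,f_2\rangle$ is trivial. But the map
$\operatorname{dlog}:K_2(R_\fm)\to\Omega^2_{R_\fm}$ sends this symbol to
$\pm df_1\wedge df_2$, which is nonzero modulo $\fm$. This is a contradiction.

Thus $R$ is a domain, of dimension $d\le2n$. Take $d$ general linear combinations
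$x_1,\dots,x_d$ of generators of $\fm$. They generate a reduction of $\fm R_\fm$,
and after shrinking $X$ we have $\fm^{r+1}=(x_1,\dots,x_d)\fm^r$ for some $r$.
The image of $\fp$ in $\fm/\fm^2$ is nonzero and $\dim\fm/\fm^2>d$, so
\eqref{eq:general} holds.

Put $i=\max(1,d-n)$. Then $i\le n$, and either $i=1$ or $i\le d/2$. By
Proposition \ref{conn}, $F_{HH}(R)$ is $n$-connected. Now Corollary \ref{vanish}
contradicts Proposition \ref{nonvanish}.
\end{proof}

In \cite{HW}, the passage from $\bbL$ to affine open sets uses the coherence of
$cdh$ cohomology, which is obtained from resolution of singularities. We use
transfers and Vorst's localization argument instead.

\begin{lem}\label{local}
Let $X$, $\cL$ and $\bbL$ be as in Theorem \ref{main}. If $K_i(X)\to K_i(\bbL)$ is
an isomorphism for all $i\le m$, then $X$ is covered by $K_m$-regular affine open
sets.
\end{lem}

\begin{proof}
Let $p$ be the characteristic exponent of $k$, and fix $i\le m$. For $a\ge1$, let
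$N_a$ be the kernel of $K_i(\Spec\Sym\cL^a)\to K_i(X)$. By assumption $N_1=0$.
The inclusion $\Sym\cL^a\subset\Sym\cL$ is finite and flat. By the projection
formula, $N_a$ is killed by $\sum_{0\le l<a}[\cL^l]\in K_0(X)$. This element
differs from $a$ by a nilpotent, so $N_a$ is killed by a power of $a$. If $a$ is
prime to $p$, it acts invertibly on the $NK$-groups of $k$-algebras \cite{Wmod},
and hence on $N_a$ by Zariski descent. So $N_a=0$ for all such $a$.

The scheme $X$ is covered by affine opens $j:X_f\to X$ on which $\cL$ is trivial,
with $f\in H^0(X,\cL^b)$ and $b$ a positive multiple of $p$. Using multiplication
by $f$, form the flat augmented $\cO_X$-algebra
\[
\cS=\colim_r\ \Sym(\cL^{1+rb})=\cO_X\oplus\bigoplus_{l\ge1}j_*j^*\cL^l.
\]
By the first paragraph, $K_i(\Spec\cS)=K_i(X)$. The map $\Spec\cS\to X$ is flat,
and it is an isomorphism over the zero scheme of $f$. By excision \cite[7.1]{TT},
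it induces an equivalence on $K$-theory with support there. Over $X_f$ it is the
affine line. The localization sequences now give $NK_i(X_f)=0$.

Finally, any ring with $NK_i=0$ for all $i\le m$ is $K_m$-regular, by a theorem
of Davis \cite[Cor.\,3]{Davis} which rests on work of Quinn.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $n=\lceil d/2\rceil$. Apply Lemma \ref{local} with $m=n+1$, and then apply
Corollary \ref{affine} to each of the resulting open sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{codim}]
By Lemma \ref{local}, we may assume that $X=\Spec R$ is $K_{n+1}$-regular. Let
$\xi$ be a point of codimension $h\le2n$, and shrink $X$ so that every component
contains $\xi$. Lift a transcendence basis of $k(\xi)$ to elements
$u_1,\dots,u_s$ of $R$. Then $R\oo_{k[u]}k(u)$ is a localization of $R$ whose
spectrum contains $\xi$. It has finite type and dimension $h$ over the perfect
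field $k(u)$, so it is regular by Corollary \ref{affine}.
\end{proof}

\section{Two examples}\label{sec:ex}

\begin{ex}
Let $R=k[u,v]/(uv)$. Milnor's Mayer--Vietoris sequence for the ideals $(u)$ and
$(v)$ starts at $K_2$, and shows that $K_i(R[t_1,\dots,t_r])=K_i(k)$ for $i\le1$.
So there are singular $K_1$-regular algebras in every positive dimension, and the
bound in Theorem \ref{main} is sharp for $d=1$ and $d=2$. We do not know whether
it is sharp for any $d\ge3$.
\end{ex}

\begin{ex}
Let $\kappa$ be an imperfect field and $\kappa'=\kappa(a^{1/p})$, where $a$ is not
a $p$th power. Then $\kappa'$ is $K_m$-regular for all $m$ but is not smooth over
$\kappa$. So Theorem \ref{main}, as stated, needs a perfect field. Moreover
$\kappa'\oo_\kappa\kappa'$ is not reduced, so Proposition \ref{val} fails over
$\kappa$. This prevents us from working over $k(u_1,\dots,u_s)$ in characteristic
$p$, as we did in the proof of Corollary \ref{codim}.
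\end{ex}

\end{document}
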